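# Amiot's conjecture and Hodge-to-de Rham degeneration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $d$-dimensional form of Amiot's conjecture is false for every $d\ge 3$. The counterexamples are algebraic Calabi–Yau triangulated categories in characteristic zero none of whose dg enhancements carries a Calabi–Yau structure. We then show that the obstruction vanishes for smooth and proper periodic dg categories, by proving the Kontsevich–Soibelman degeneration conjecture in the $\mathbb Z/2$-graded case. For $d=2$ we prove that positively graded 2-Calabi–Yau tilted algebras are Jacobian, and we answer a question of Kalck and Yang in the negative.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic zero. Triangulated categories with cluster-tilting objects are assumed $k$-linear, Hom-finite, idempotent complete and algebraic. Amiot's conjecture ([Am, Question 2.20], [KY, Conjecture 1.1]) and its generalisation to higher dimensions [KL, §1.3] read as follows.

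> **(A$_d$)** A $d$-Calabi–Yau triangulated category with a $d$-cluster-tilting object is triangle equivalent to the cluster category of a $(d+1)$-dimensional deformed dg preprojective algebra.

For $d=2$ these are the cluster categories of quivers with potential.

**Known results.** Keller and Reiten [KR] proved the acyclic case. Kalck and Yang [KY] wrote every such category as $\operatorname{per}\Gamma/\mathcal D_{fd}(\Gamma)$, and showed that a positive answer to their Question 5.5 would imply (A$_2$).

The strongest result is due to Keller and Liu [KL], with a pseudocompactness hypothesis later removed by Tomonaga [To]. It says that the conclusion holds *if some dg enhancement carries a right Calabi–Yau structure*, that is, if the Serre trace extends to cyclic homology. It remained open whether this hypothesis is automatic. Jasso and Muro [JM2] found a Serre trace in characteristic 2 that does not lift to a bimodule Calabi–Yau structure, but other Serre traces on the same category do lift.

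**Theorem A.** *For every $d\ge3$ there is a smooth connective bimodule $(d+1)$-Calabi–Yau dg algebra $\Gamma$ with $H^0\Gamma$ finite-dimensional such that $\mathcal C=\operatorname{per}\Gamma/\mathcal D_{fd}(\Gamma)$ has the following properties.*

1. *$\mathcal C$ is $d$-Calabi–Yau and has a $d$-cluster-tilting object.*
2. *No dg enhancement of $\mathcal C$ carries a right $d$-Calabi–Yau structure.*

*In particular, (A$_d$) is false for every $d\geq 3$.*

The obstruction is a failure of Hodge-to-de Rham degeneration. Kontsevich and Soibelman conjectured degeneration for smooth and proper dg categories, including $\mathbb Z/2$-graded ones ([KS], [KKP]). Kaledin [Ka] proved the $\mathbb Z$-graded case, and Mathew [Ma] gave a second proof. A nonzero periodic category is never proper over $k$, so these results do not cover it. To my knowledge the $\mathbb Z/2$-graded case was open; it is still imposed as a hypothesis in, for example, [pC, Conjecture 6.9].

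**Theorem B.** *Let $\mathcal A$ be a smooth and proper $\mathbb Z/2$-graded dg category over any field of characteristic zero. Then its Hodge-to-de Rham spectral sequence degenerates: $HC^-(\mathcal A)\to HH(\mathcal A)$ is surjective.*

**Corollary.** *Let $\mathcal A$ be a pretriangulated dg category, smooth and proper over $k[\sigma^{\pm1}]$ with $\sigma$ of nonzero even degree, whose Serre bimodule over $k[\sigma^{\pm1}]$ is $\mathcal A[d]$. Then $\mathcal A$ has a right $d$-Calabi–Yau structure over $k$. Hence (A$_d$) holds for $H^0\mathcal A$.*

For $d=2$ we prove the following. Part (1) was known for monomial algebras [GE].

**Theorem C.**

1. *Let $T$ be a basic cluster-tilting object in a 2-Calabi–Yau category $\mathcal C$. Suppose $\Lambda=\operatorname{End}(T)$ has a non-negative grading with $\Lambda_0$ semisimple. Then $\Lambda$ is the complete Jacobian algebra of a quiver with potential $(Q,W)$. If $\Lambda$ is also self-injective, then $\mathcal C\simeq\mathcal C_{(Q,W)}$.*
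2. *Question 5.5 of [KY] has a negative answer.*

The general case of (A$_2$) is neither proved nor disproved here.

## 2. Conventions and quoted results

In §§2–5 degrees are homological, and *connective* means concentrated in degrees $\ge0$. We write $(C(R),b,B)$ for the normalised Hochschild complex and $CC_n=C_n\oplus C_{n-2}\oplus\cdots$ for the cyclic complex. Connes' exact sequence is
$$HH_n\xrightarrow{I}HC_n\xrightarrow{S}HC_{n-2}\xrightarrow{B}HH_{n-1}.$$

Let $\Gamma$ be smooth, with bimodule dual $\Gamma^\vee$. A class $\eta\in HH_n(\Gamma)=\operatorname{Hom}(\Gamma^\vee[n],\Gamma)$ is *nondegenerate* if it is an isomorphism. We call $\Gamma$ *bimodule $n$-Calabi–Yau* if such a class exists, and *exact $n$-Calabi–Yau* if one exists with $I\eta=0$. A *right $d$-Calabi–Yau structure* is a linear form on $HC_{-d}$ that induces Serre duality.

We use three known results.

**(F1)** ([Gu, Theorem 2.2], [To, Theorem B].) Let $\Gamma$ be smooth, connective and bimodule $(d+1)$-Calabi–Yau, with $H_0\Gamma$ finite-dimensional. Then $\operatorname{per}\Gamma/\mathcal D_{fd}(\Gamma)$ is Hom-finite, idempotent complete and $d$-Calabi–Yau. The image $T$ of $\Gamma$ is $d$-cluster-tilting, and $\Gamma\simeq\tau_{\ge0}\operatorname{REnd}(T)$.

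**(F2)** ([KL, Theorem 6.2.1], [To, Theorem D], [VdB].) The cluster categories in (A$_d$) have enhancements with right $d$-Calabi–Yau structures. Conversely, suppose an enhancement has such a structure and $T$ is a basic $d$-cluster-tilting object. Then $\tau_{\ge0}\operatorname{REnd}(T)$ is quasi-isomorphic to a deformed dg preprojective algebra, and the category is its cluster category. In particular, $\tau_{\ge0}\operatorname{REnd}(T)$ is smooth and exact $(d+1)$-Calabi–Yau.

Completions cause no difficulty here. For a connective pseudocompact dg algebra with degreewise finite-dimensional homology, the completed and ordinary tensor powers are quasi-isomorphic by the Künneth formula.

**(F3)** ([Ke2, Theorem 1.1 and its proof].) Let $R$ be smooth and $\Theta$ a cofibrant model of $R^\vee[n-1]$. Let $\lambda\in HH_{n-1}(R,\Theta)$ correspond to the identity of $R$. Then $B\lambda\in HH_n(T_R\Theta)$ is nondegenerate.

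**A pairing.** For a finite-dimensional module $M$ over an algebra $A$, we have $\operatorname{Ext}^n_A(M,M)=HH^n(A,\operatorname{End}_kM)$. Cap product and trace pair this space with $HH_n(A)$:
$$\langle f,\,a_0\otimes\dots\otimes a_n\rangle=\operatorname{tr}\big(a_0\,f(a_1,\dots,a_n)\big).$$

**Lemma 2.1.** *Let $\Gamma$ be smooth and connective with $H_0\Gamma=A$. Let $\eta\in HH_n(\Gamma)$ be nondegenerate, with image $\bar\eta\in HH_n(A)$. Suppose $\operatorname{End}_A(M)=k$. Then $f\in\operatorname{Ext}^n_A(M,M)$ has nonzero image in $\operatorname{Ext}^n_\Gamma(M,M)$ if and only if $\langle f,\bar\eta\rangle\neq0$.*

*Proof.* Cap product with $\eta$ is an isomorphism $\operatorname{Ext}^n_\Gamma(M,M)\to HH_0(A,\operatorname{End}_kM)$. The target is dual to $\operatorname{End}_A(M)$, so the trace identifies it with $k$. The image of $f$ is sent to $\langle f,\bar\eta\rangle$. ∎

## 3. Highly divisible classes in cyclic homology

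The algebraic input for Theorem A is a nonzero cyclic class on a finite-dimensional local algebra that is divisible by a prescribed power of $S$. We obtain it from the bounded Euler class of surface groups. The first lemma is a quantitative form of an argument of Goodwillie [Go].

**Lemma 3.1.** *Let $R\to A$ be either a surjection of algebras with square-zero kernel, or the map from a connective dg algebra to $A=H_0R$. Then $S^jHC_{3j}(A)$ lies in the image of $HC_j(R)$.*

*Proof.* Filter $R$ by the powers of the kernel in the first case, and by $F^i=\tau_{\ge i}R$ in the second. In both cases $CC(R)/F^1$ computes $HC(A)$, and $F^{j+1}CC(R)$ vanishes in degrees $<j$.

We have $\operatorname{gr}CC(R)=CC(\operatorname{gr}R)$. By [Go], every derivation $D$ satisfies $L_DS=0$ on cyclic homology. Applied to the Euler derivation, this gives $S=0$ on $H_*(\operatorname{gr}^iCC(R))$ for $i\ge1$.

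Therefore $S^j\colon H_{3j-1}(F^1CC)\to H_{j-1}(F^1CC)$ lands in the image of $H_{j-1}(F^{j+1}CC)=0$. The connecting homomorphism commutes with $S$, so it kills $S^jHC_{3j}(A)$. ∎

**Lemma 3.2.** *For every $r\geq 1$ there are a finite-dimensional local algebra $A_1$, a cyclic 1-cocycle $\phi$ on $A_1$, and a class $y\in HC_{2r+1}(A_1)$ with $\phi(S^ry)\ne0$.*

*Proof.* **The group.** Let $\pi$ be the fundamental group of a closed surface of genus 2, acting on the circle at infinity. Lift each $g\in\pi$ to the homeomorphism $\tilde g$ of $\mathbb R$ with $\tilde g(0)\in[0,1)$. This represents the Euler class by a normalised cocycle with values in $\{0,1\}$, and the class is rationally nonzero [Gh].

Put $\bar G=\pi^r\times\mathbb Z$. Let $e$ be the sum of the $r$ Euler cocycles and $\chi\colon\bar G\to\mathbb Z$ the last projection. Then
$$0\le e\le r,\qquad \chi\cup e^r\neq0\ \text{ in } H^{2r+1}(\bar G,k).$$
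Let $G$ be the set $\bar G\times\mathbb Z$ with product $(g,i)(h,j)=(gh,\,i+j+e(g,h))$, and let $z$ be the central element $(1,1)$.

For $L\ge1$, a subscript $L$ denotes the summand of a Hochschild or cyclic complex spanned by the tuples with product $z^L$. By Burghelea's theorem [Bu],
$$HC_*(kG)_L\cong H_*(G/\langle z^L\rangle,k)=H_*(\bar G,k),$$
and Connes' sequence is the Gysin sequence. Thus $S$ is a nonzero multiple of $e\cap-$.

Define $\phi(g_0,g_1)=\chi(g_1)$ if $g_0g_1=z^L$, and $0$ otherwise. This cyclic cocycle corresponds to $\chi\in H^1(\bar G,k)$. Hence $\phi\circ S^r\ne0$ on $HC_{2r+1}(kG)_L$.

**The positive part.** Since $e\ge0$, the identity and the elements $(g,j)$ with $j\ge1$ form a monoid. Let $P$ be its monoid algebra, so that $kG=P[z^{-1}]$. We claim that for fixed $j$ the map $HH_j(P)_L\to HH_j(kG)_L$ is bijective for large $L$.

The group $HH_j(kG)_L$ is the colimit of the groups $HH_j(P)_{L'}$, $L'\geq L$, under multiplication by $z$. So it suffices to show that, for each $j$, we have $HH_j(P,P/zP)_L=0$ for large $L$.

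The algebra $P$ is free over $k[z]$, with basis consisting of $1$ and the elements $(g,1)$ for $g\ne1$. The $p$-th term of the bar resolution of $P$ over $k[z]$ is a sum of copies of $P\otimes_{k[z]}P$, indexed by $p$-tuples of basis elements. Each copy has the two-term free resolution given by $z\otimes1-1\otimes z$. All of this respects the $G$-gradings.

Hence $HH_j(P,P/zP)$ is filtered by subquotients of spaces with bases of $G$-degrees $v_0\cdots v_pz^{\epsilon}$. Here the $v_i$ are basis elements, $\epsilon\in\{0,1\}$ and $p+\epsilon=j$. The second coordinate of such a product is at most $(j+1)(r+1)$. The $L$-component therefore vanishes for larger $L$, which proves the claim.

By Connes' sequence, $HC_{2r+1}(P)_L\cong HC_{2r+1}(kG)_L$ for large $L$. Fix such an $L$ and choose $y\in HC_{2r+1}(P)$ with $\phi(S^ry)\neq0$.

**Truncation.** The cocycle $\phi$ descends to the quotient of $P$ by the ideal spanned by the $(g,j)$ with $j>L$. In this quotient every product of $L+1$ non-identity monoid elements vanishes. Let $A_1$ be the subalgebra generated by the finitely many monoid elements occurring in a cycle representing $y$. It is finite-dimensional and local. ∎

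Next we make such a class detectable by a module.

**Proposition 3.3.** *For every $n\ge2$ there are a basic finite-dimensional algebra $A$, a finite-dimensional module $M$ with $\operatorname{End}_A(M)=k$, and classes $f\in\operatorname{Ext}^n_A(M,M)$ and $q\in HH_n(A)$ such that:*

- (a) *$\langle f,q\rangle\ne0$;*
- (b) *$\langle f,-\rangle$ vanishes on $\ker I$;*
- (c) *$Iq\in S^nHC_{3n}(A)$.*

*Proof.* **Degree one.** Apply Lemma 3.2 with $r=3n+1$. Write $A_1=F/J$, where $F$ is free on finitely many generators $x_i$ mapping to the radical. Choose a faithful matrix representation $V$ of $A_1$.

The trace form is nondegenerate, so there are matrices $\partial x_i$ with $\operatorname{tr}(a\,\partial x_i)=\phi(a,x_i)$ for all $a\in A_1$. Extend $\partial$ to a derivation $F\to\operatorname{End}_kV$. Then
$$\operatorname{tr}(a_0\,\partial a_1)=\phi(a_0,a_1)\quad\text{for all } a_0,a_1\in F,$$
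because both sides are Hochschild cocycles and they agree when $a_1$ is a generator. In particular $\operatorname{tr}\circ\,\partial=0$.

The derivation $\partial$ descends to the finite-dimensional local algebra $A_2=F/J^2$. By Lemma 3.1, $S^{2n+1}y$ lifts to $HC_{2n+1}(A_2)$. This gives a cycle $c_0+c_1u+\dots+c_nu^n$ for $b+uB$ modulo $u^{n+1}$, with $c_0\in C_1(A_2)$ and $\phi(c_0)\ne0$.

**Degree $n$.** Put $A_3=A_2^{\otimes n}$ and $M_3=V^{\otimes n}$. The shuffle product extends to a $k[u]$-linear chain map for $b+uB$ [Lo, §4.3]. So the shuffle product $q=c_0\times\dots\times c_0$ extends to a cycle modulo $u^{n+1}$. This gives (c).

Let $\partial_i\colon A_3\to\operatorname{End}_kM_3$ be the derivation that applies $\partial$ in the $i$-th factor, and put
$$f=\sum_{w\in\mathfrak S_n}\operatorname{sgn}(w)\,\partial_{w(1)}\cup\dots\cup\partial_{w(n)}.$$
Then $\langle f,q\rangle=n!\,\phi(c_0)^n\neq 0$, which is (a).

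For pure tensors $a_j=a_j^1\otimes\dots\otimes a_j^n$ we have
$$\operatorname{tr}f(a_1,\dots,a_n)=\det\big(\operatorname{tr}(a^i_1\cdots\partial a^i_j\cdots a^i_n)\big)_{i,j}.$$
The $i$-th row sums to $\operatorname{tr}\partial(a_1^i\cdots a_n^i)=0$, so the determinant vanishes. Every chain in the image of $B$ is a sum of tensors beginning with $1$. This gives (b).

**Removing endomorphisms.** Choose a surjection $A_3^m\to M_3$. It defines a module $M=(k,M_3)$ over
$$A=\begin{pmatrix}k&A_3^m\\0&A_3\end{pmatrix},$$
and $\operatorname{End}_A(M)=k$. The inclusion $k\times A_3\subset A$ induces isomorphisms on Hochschild homology [Lo, 1.2.15], and hence on cyclic homology.

Moreover, $A$ is the tensor algebra of a projective $(k\times A_3)$-bimodule. So restriction $\operatorname{Ext}^n_A(M,M)\to\operatorname{Ext}^n_{A_3}(M_3,M_3)$ is bijective for $n\ge2$. Thus $f$ and $q$ transfer to $A$ with the same properties. ∎

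## 4. Proof of Theorem A

We realise $q$ as the fundamental class of a Calabi–Yau dg algebra. We use Keller's deformed Calabi–Yau completion. Yeung showed that it is Calabi–Yau when the deformation class lifts to negative cyclic homology (see [Ke2]). Our construction uses only the first step of such a lift.

**Proposition 4.1.** *Let $n\ge4$, let $A$ be finite-dimensional, and let $q\in HH_n(A)$ satisfy $Iq\in S^nHC_{3n}(A)$. Then there are a smooth connective dg algebra $\Gamma$ with $H_0\Gamma=A$ and a nondegenerate class $\eta\in HH_n(\Gamma)$ with $I\bar\eta=Iq$.*

*Proof.* **Step 1: lifting $q$.** Choose a connective free dg resolution $R^\infty\to A$ with finitely many generators in degrees 0 and 1. Let $R$ be the subalgebra on the generators of degree $\le n-3$. Since $n\ge4$, we have $H_0R=A$.

The algebras $R$ and $R^\infty$ agree in degrees $\le n-3$. So $HC_j(R)\to HC_j(A)$ is bijective for $j\le n-4$ and surjective for $j=n-3$.

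By Lemma 3.1, $Iq$ lifts to $\tilde q\in HC_n(R)$. The class $S^2\tilde q$ vanishes, because its image in $HC_{n-4}(A)$ does. So $S\tilde q=I[c]$ for a cycle $c\in C_{n-2}(R)$. We may alter $[c]$ by any element of the image of $B$.

**Step 2: normalising $c$.** We arrange that $[c]$ maps to zero in $HH_{n-2}(R,A)$.

Its image in $HH_{n-2}(A)$ lies in $\ker I=B\,HC_{n-3}(A)$. By the surjectivity in Step 1, we may assume this image is zero. Then $c$ becomes a boundary in $C(R^\infty,A)$.

Modulo $C(R,A)$, the chains of degree $n-1$ in that complex are sums $\sum a_i\otimes w_i$ with $w_i\in R^\infty_{n-2}$. So in $C(R,A)$ the cycle $c$ is homologous to a sum $\sum a_i\otimes z_i$, with cycles $z_i\in R_{n-3}$.

Lift $a_i$ to $\tilde a_i\in R_0$. The $z_i$ map to zero in $A$. The boundary of $\sum 1\otimes\tilde a_i\otimes z_i$ therefore shows that $\sum a_i\otimes z_i$ is homologous to $B(\sum\tilde a_iz_i)$. Subtracting this last cycle from $c$ achieves our aim.

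Now represent $\tilde q$ by a cycle $(c',c,0,\dots)$, so that $bc'+Bc=0$. Only finitely many generators occur in $c$, in $c'$, and in a chain bounding $c$ in $C(R,A)$. Passing to a dg subalgebra on finitely many generators, including those of degrees 0 and 1, we may assume $R$ is finitely generated.

**Step 3: the algebra.** The bimodule resolution $K_R=\operatorname{cone}(\Omega^1R\to R\otimes R)$ is semifree on finitely many generators, of degrees between $0$ and $n-2$. So $\Theta=K_R^\vee[n-1]$ has generators of degrees between $1$ and $n-1$.

Let $\lambda\in C_{n-1}(R,\Theta)$ represent the class in (F3). The class $[c]$ corresponds to a closed bimodule map $\delta\colon\Theta\to R$ of degree $-1$ with $[\delta_*\lambda]=[c]$. Put
$$\Gamma=(T_R\Theta,\ \mathrm d+\delta).$$
This is a connective free dg algebra on finitely many generators, so it is smooth.

By Step 2 the composite $\Theta\to R\to A$ is null-homotopic. A null-homotopy is a map $\Theta\to A$ of degree 0, and every such map is zero. So the composite is zero, and $H_0\Gamma=A$.

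**Step 4: the fundamental class.** In $C(\Gamma)$ we have $b\lambda=\delta_*\lambda$. After adding a chain of $C(R)$ to $\lambda$, we have $b\lambda=c$. Put
$$\eta=c'-B\lambda .$$
Then $b\eta=bc'+Bc=0$. In $CC(\Gamma)$ the cycles $(\eta,0,\dots)$ and $(c',c,0,\dots)$ differ by the boundary of $(0,\lambda,0,\dots)$. Hence $I\bar\eta=Iq$.

Filter $\Gamma$ by the number of factors from $\Theta$. The associated graded algebra is the undeformed $T_R\Theta$, and $\operatorname{gr}K_\Gamma=K_{T_R\Theta}$. The cycle $\eta$ defines a map $K_\Gamma^\vee[n]\to\Gamma$ that raises the filtration by at most one.

Its associated graded map is defined by $-B\lambda$, so it is a quasi-isomorphism by (F3). Both filtrations are exhaustive and bounded below. Therefore $\eta$ is nondegenerate. ∎

To rule out *all* enhancements we need an invariant of the triangulated category.

**Lemma 4.2.** *Let $T$ be $d$-cluster-tilting in $\mathcal C$, let $A=\operatorname{End}(T)$, and let $M\in\operatorname{mod}A$. Given an enhancement of $\mathcal C$, put $\Gamma'=\tau_{\ge0}\operatorname{REnd}(T)$. Then the kernel of $\operatorname{Ext}^*_A(M,M)\to\operatorname{Ext}^*_{\Gamma'}(M,M)$ does not depend on the enhancement.*

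*Proof.* Choose a map $T_1\to T_0$ in $\operatorname{add}T$ presenting $M$, and a triangle $X_2\to T_1\to T_0\to$. For $2\le i\le d$ choose triangles $X_{i+1}\to T_i\to X_i\to$ in which $T_i\to X_i$ is a right $\operatorname{add}T$-approximation. Then $T_{d+1}:=X_{d+1}$ lies in $\operatorname{add}T$.

We obtain a complex of projective $A$-modules $P_\bullet=\operatorname{Hom}(T,T_\bullet)$ with an augmentation to $M$. Its construction uses only the triangulated structure.

Consider the functor $G=\tau_{\ge0}\operatorname{RHom}(T,-)\colon\mathcal C\to\mathcal D(\Gamma')$. It sends the triangles with $i\ge2$ to triangles, because $GT_i\to GX_i$ is surjective on $H_0$. The first triangle gives a triangle $GX_2\to GT_1\to Y\to$, where $Y$ is the fibre of $GT_0\to M$.

Thus $M$ is a convolution of the complex $GT_\bullet$ in $\mathcal D(\Gamma')$. It follows that $M\otimes^{L}_{\Gamma'}A\cong P_\bullet$, compatibly with the augmentations. By adjunction, the map in the lemma is
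$$\operatorname{Hom}_{\mathcal D(A)}(M,M[*])\to\operatorname{Hom}_{\mathcal D(A)}(P_\bullet,M[*]),$$
which does not involve the enhancement. ∎

*Proof of Theorem A.* Let $n=d+1$. Take $A,M,f,q$ from Proposition 3.3, and $\Gamma,\eta$ from Proposition 4.1. Property (1) is (F1).

By (a) and (b), $\langle f,\bar\eta\rangle=\langle f,q\rangle\ne0$. By Lemma 2.1, $f$ has nonzero image in $\operatorname{Ext}^n_\Gamma(M,M)$.

Suppose some enhancement of $\mathcal C$ has a right $d$-Calabi–Yau structure. By (F2), the corresponding $\Gamma'$ has a nondegenerate class $\eta'$ with $I\eta'=0$. Then $\langle f,\bar\eta'\rangle=0$ by (b). So $f$ has zero image in $\operatorname{Ext}^n_{\Gamma'}(M,M)$, contradicting Lemma 4.2. This proves (2).

Finally, (A$_d$) fails by the first statement of (F2). ∎

## 5. Proof of Theorem B

A $\mathbb Z/2$-graded dg category over a field $K$ is the same as a dg category over $K[\beta^{\pm1}]$ with $|\beta|=2$. Hochschild homology is taken over this ring. The Hodge-to-de Rham spectral sequence is the homotopy fixed point spectral sequence of the circle action.

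Lifting to ring spectra and using Frobenius is the method of Kaledin [Ka] and Mathew [Ma]. The dualisability argument is that of Antieau, Mathew and Nikolaus [AMN]. The point here is to lift to complex $K$-theory, whose Tate construction $KU^{tC_p}$ is an even periodic field of characteristic zero. Topological Hochschild homology relative to $KU$ also appears in work of Efimov, Scholze and Wagner on $q$-de Rham cohomology.

We use two standard facts about $\mathbb E_\infty$-rings $E$.

**(F4)** ([Lu, Chapter 11]; see also [Ma, §2].) Smooth and proper $E$-linear categories are the dualisable objects among small idempotent complete stable $E$-linear categories. If $E$ is a filtered colimit of $\mathbb E_\infty$-rings, every smooth and proper $E$-linear category descends to a smooth and proper category over some stage. For discrete rings the descent statement is due to Toën.

**(F5)** ([NS], [AMN], [Ma].) The functor $THH$ is symmetric monoidal from $E$-linear categories to $THH(E)$-modules in cyclotomic spectra. In particular, the Frobenius $\varphi\colon THH\to THH^{tC_p}$ is a monoidal natural transformation. Put $HH(\mathcal X/E)=THH(\mathcal X)\otimes_{THH(E)}E$. This is an $E$-module with circle action, and it is perfect over $E$ when $\mathcal X$ is smooth and proper.

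For a module over an even periodic field, "dimension" means $\dim\pi_0+\dim\pi_1$.

**Step 1: reduction to $K=\mathbb Q$.** By (F4), $\mathcal A$ descends to $R[\beta^{\pm1}]$ for a finitely generated $\mathbb Q$-subalgebra $R\subset K$. After localising $R$, the Hochschild homology is free and commutes with base change.

Suppose the spectral sequence over $R$ has a nonzero differential. The first one is a nonzero matrix over $R$, and it remains nonzero at some closed point. So it suffices to treat number fields $K$.

For these, $\mathcal A$ is smooth and proper over $\mathbb Q[\beta^{\pm1}]$. Its Hochschild homology is the same over both base rings, because $HH(K/\mathbb Q)=K$.

So let $K=\mathbb Q$. We have $\mathbb Q[\beta^{\pm1}]\simeq KU\otimes\mathbb Q=\operatorname{colim}_NKU[1/N]$. By (F4), $\mathcal A$ descends to a smooth and proper category $\tilde{\mathcal A}$ over $E=KU[1/N]$ for some $N$.

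**Step 2: circle actions.** The ring $E^{hS^1}$ is even periodic, with $\pi_0$ equal to $O=\mathbb Z[1/N][[t]]$. Let $M$ be an $E$-module with circle action. The complex orientation gives the following standard identities:
$$M^{hS^1}/t\simeq M,\qquad M^{hC_p}\simeq M^{hS^1}/\big((1+t)^p-1\big),\qquad M^{tC_p}\simeq M^{hC_p}[t^{-1}].$$
Moreover $M^{hS^1}$ is $t$-complete. Hence
$$M^{tC_p}\simeq M^{hS^1}\otimes_{E^{hS^1}}E^{tC_p}.\tag{5.1}$$
For a prime $p\nmid N$, the ring $E^{tC_p}$ is even periodic with $\pi_0=\mathbb Q_p(\zeta_p)$, where $t\mapsto\zeta_p-1$.

Suppose $M$ is perfect over $E$. The groups $\pi_iM^{hS^1}$ are derived $t$-complete and finitely generated modulo $t$, so they are finitely generated over $O$. Since $O$ is regular of finite dimension, $M^{hS^1}$ is a perfect $E^{hS^1}$-module.

For two such modules $M,M'$, the map
$$M^{hS^1}\otimes_{E^{hS^1}}M'^{hS^1}\to(M\otimes_EM')^{hS^1}$$
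is a map of $t$-complete modules and an equivalence modulo $t$. So it is an equivalence. By (5.1), $M\mapsto M^{tC_p}$ is symmetric monoidal on modules that are perfect over $E$.

**Step 3: Frobenius.** Fix $p\nmid N$. Let $\psi$ be the composite $THH(E)\xrightarrow{\varphi}THH(E)^{tC_p}\to E^{tC_p}$. For smooth and proper $\mathcal X$, Frobenius induces a map
$$THH(\mathcal X)\otimes_{THH(E),\psi}E^{tC_p}\longrightarrow HH(\mathcal X/E)^{tC_p}.\tag{5.2}$$
By (F5) and Step 2, this is a monoidal transformation between symmetric monoidal functors. Every $\mathcal X$ is dualisable, so (5.2) is an equivalence.

Since $E^{tC_p}$ is rational, $\psi$ factors through $THH(E)\otimes\mathbb Q=HH(\mathbb Q[\beta^{\pm1}]/\mathbb Q)$. This is the free $\mathbb E_\infty$-algebra over $\mathbb Q[\beta^{\pm1}]$ on one class $d\beta$ of degree 3. As $\pi_3E^{tC_p}=0$, the map $\psi$ factors, up to homotopy of $\mathbb E_\infty$-maps, through the augmentation to $\mathbb Q[\beta^{\pm1}]$.

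Put $M=HH(\tilde{\mathcal A}/E)$, and let $r$ be the dimension of $M\otimes\mathbb Q=HH(\mathcal A)$. For $\mathcal X=\tilde{\mathcal A}$, the left side of (5.2) is then a base change of $M\otimes\mathbb Q$. Therefore
$$\dim M^{tC_p}=r\quad\text{for every }p\nmid N.\tag{5.3}$$

**Step 4: conclusion.** Let $H=\pi_0M^{hS^1}\oplus\pi_1M^{hS^1}$, and let $s$ be its generic rank over $O$. Choose $0\ne g\in O$ such that both summands become free over $O[1/g]$.

Write $g=t^j(g_0+g_1t+\cdots)$ with $g_0\neq0$. Choose $p\nmid N$ such that $g_0$ is a $p$-adic unit. Then $g$ has nonzero image in $\mathbb Q_p(\zeta_p)$. So (5.1) and (5.3) give $s=r$.

The equivalence $M^{hS^1}/t\simeq M$ gives an injection
$$(H/tH)\otimes\mathbb Q\hookrightarrow(\pi_0M\oplus\pi_1M)\otimes\mathbb Q.$$
The source has dimension at least $s$ by semicontinuity, and the target has dimension $r=s$. So the map is onto. Thus $HH(\mathcal A)$ is spanned by classes coming from $M^{hS^1}$, and hence from $(M\otimes\mathbb Q)^{hS^1}=HC^-(\mathcal A)$. ∎

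*Proof of the Corollary.* Put $\Bbbk=k[\sigma^{\pm1}]$. Sending $\sigma$ to a power of $\beta$ makes $k[\beta^{\pm1}]$ finite free over $\Bbbk$, so Theorem B gives degeneration over $\Bbbk$. Lifting a basis of $HH(\mathcal A/\Bbbk)$ to $HC^-$ trivialises the circle action. Hence $HH(\mathcal A/\Bbbk)\to HC(\mathcal A/\Bbbk)$ is injective.

The isomorphism of the Serre bimodule with $\mathcal A[d]$ is given by a nondegenerate $k$-linear form on $HH_{-d}(\mathcal A/\Bbbk)$. Extend it to $HC_{-d}(\mathcal A/\Bbbk)$ and pull it back to $HC_{-d}(\mathcal A/k)$. This is a right $d$-Calabi–Yau structure. The last assertion follows from (F2). ∎

## 6. Proof of Theorem C

In this section degrees are cohomological and paths are composed from left to right.

Let $\Gamma$ be a minimal complete dg quiver algebra whose arrows are:

- the arrows $a$ of a finite quiver $Q$, in degree 0;
- finitely many arrows $v$ of degree $-1$;
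- one loop $t_i$ of degree $-2$ at each vertex.

Put $t=\sum t_i$ and $\Lambda=H^0\Gamma=\widehat{kQ}/J$, assumed finite-dimensional. Let $\mathfrak m$ be the arrow ideal of $\widehat{kQ}$.

The standard bimodule resolution of $\Gamma$ shows that $U=H^3(\Gamma^\vee)=HH^3(\Gamma,\Lambda\otimes\Lambda)$ is generated by elements dual to the $t_i$. It also identifies $\operatorname{Hom}_{\Lambda^e}(U,\Lambda)=HH_3(\Gamma,\Lambda)$ with the set of $u\in\bigoplus e_i\Lambda e_i$ such that
$$\partial_v(u\,\mathrm dt)\in J\quad\text{for all }v.\tag{6.1}$$
Here $\partial_v$ is the cyclic derivative, and $u$ is lifted to $\widehat{kQ}$. The map $U\to\Lambda$ is onto exactly when $u$ is a unit.

### Proof of (1)

By [KY, Theorems 2.3 and 4.1], $\Lambda=H^0\Gamma$ for a minimal complete dg quiver algebra $\Gamma$ with bifunctorial isomorphisms
$$D\operatorname{Hom}(X,Y)\cong\operatorname{Hom}(Y,X[3]),\qquad X\in\operatorname{mod}\Lambda,\ Y\in\mathcal D_{fd}(\Gamma).\tag{6.2}$$
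Applied to simple modules, (6.2) shows that $\Gamma$ has the shape above. It also shows that the coefficients of the words $av$ in $\mathrm dt$ form an invertible matrix, since they are the structure constants of the Yoneda pairing between $\operatorname{Ext}^1$ and $\operatorname{Ext}^2$.

Moreover, as bimodules,
$$U=\operatorname{Ext}^3_\Gamma(D\Lambda,\Lambda)\cong D\operatorname{Hom}(\Lambda,D\Lambda)=\Lambda.$$
So some unit $u$ satisfies (6.1). Rotate each word of $u\,\mathrm dt$, one arrow at a time, until it begins with its letter $v$. This gives
$$u\,\mathrm dt=\sum_a[a,s_a]+\sum_vv\,\partial_v(u\,\mathrm dt).$$
The linear parts of the $s_a$ form a basis of the span of the $v$. So the elements $r_a=\mathrm ds_a$ generate $J$ topologically. Applying $\mathrm d$ and using (6.1), we get
$$q:=\sum_a[a,r_a]\in\overline{J^2}.$$

Now use the grading. We may assume from the start that the arrows of $Q$ are homogeneous of positive weights, so that $J$ is homogeneous. Write $|p|$ for the weight of a path. For a cycle $p=a_1\cdots a_m$ put
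$$N(p)=\sum_j|a_j|\,a_{j+1}\cdots a_ma_1\cdots a_j,\qquad h_a(p)=\sum_{p=p'ap''}|ap''|\;p''p'.$$
The operator $N$ kills commutators, and a telescoping sum gives
$$|p|\,p-N(p)=\sum_a[a,h_a(p)].$$

If $g,g'\in J$ are homogeneous, then $h_a(gg')\in\mathfrak mJ+J\mathfrak m$. Indeed, each cut leaves one of the two factors intact, and the other factor lies in $\mathfrak m^2$.

Let $q_w$ be the component of $q$ of weight $w$. The elements
$$r'_a=r_a-\sum_{w>0}h_a(q_w)/w$$
therefore still generate $J$ topologically, and $\sum_a[a,r'_a]=0$. The last identity says that $\sum_a a\,r'_a$ is invariant under rotation. Dividing its part of length $m$ by $m$ gives a potential $W$ with $\partial_aW=r'_a$. So $\Lambda$ is Jacobian.

Suppose $\Lambda$ is also self-injective. Then $T\cong T[2]$ by [IO, Proposition 3.6], and $\mathcal C(T,T[-2])$ is the bimodule inverse to $\mathcal C(T,T[2])\cong D\Lambda$. The same holds in $\mathcal C_{(Q,W)}$. By [JM1, Theorem A], $\Lambda$ and this bimodule determine the category. Hence $\mathcal C\simeq\mathcal C_{(Q,W)}$. ∎

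### Proof of (2)

Question 5.5 of [KY] concerns a smooth, non-positive, augmented pseudocompact dg algebra $\Gamma$ with $H^0\Gamma$ finite-dimensional and $\mathcal D_{fd}(\Gamma)$ generated by the augmentation module. It asks whether (6.2) forces $\Gamma$ to be exact 3-Calabi–Yau.

Let $Q$ have arrows $x_1,x_2,y_1,y_2\colon1\to2$ and $\varepsilon\colon2\to1$, and let $W=\sum_iy_i\varepsilon x_i\varepsilon$. In the complete Ginzburg algebra write $\gamma_i=y_i^*$, so that $\mathrm d\gamma_i=\varepsilon x_i\varepsilon$. The element
$$\zeta=(\gamma_1x_2\varepsilon-\varepsilon x_1\gamma_2)\,x_2\varepsilon x_2$$
satisfies $\mathrm d\zeta=0$. Define $\Gamma$ by changing only the differential of $t$, to
$$\mathrm dt=\sum_a[a,a^*]+\zeta.$$
The ideal $J$ contains all $\varepsilon x_i\varepsilon$ and $\varepsilon y_i\varepsilon$, hence all paths of length 4. So $\Gamma$ satisfies the standing hypotheses of the question.

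**The duality (6.2) holds.** The differential of $\Gamma$ has the same quadratic part as that of the Ginzburg algebra of $(Q,0)$. Filtering by path length therefore shows that, for a simple module $X$, the complex $X\otimes^L\Gamma^\vee[3]=\operatorname{RHom}_{\Gamma^{op}}(DX,\Gamma)[3]$ has one-dimensional cohomology, in degree 0.

It follows that $X\otimes^L\Gamma^\vee[3]\cong X\otimes_\Lambda U$ for all $X\in\operatorname{mod}\Lambda$, and that $\dim U=\dim\Lambda$.

The cyclic derivatives $\partial_{\gamma_i}\zeta$ are, up to sign, paths of length 5. So $u=1$ satisfies (6.1). The resulting surjection $U\to\Lambda$ is bijective by dimension. Now (6.2) follows from the natural isomorphism $D\operatorname{Hom}(Y,Z)\cong\operatorname{Hom}(Z\otimes^L\Gamma^\vee,Y)$ of [Ke1, Lemma 4.1], with $Z=X[3]$.

**The algebra $\Gamma$ is not exact Calabi–Yau.** The reduced cyclic homology of $\Gamma$ is computed by the complex of nontrivial cyclic words (see [VdB]). A class in degree $-2$ has the form $\xi=ut+\theta$, where $\theta$ does not involve $t$. The image of $B\xi$ in $HH_3(\Gamma,\Lambda)$ is $\pm u$. So if $B\xi$ is nondegenerate, then $u$ is a unit.

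In the equation $u\,\mathrm dt+\mathrm d\theta=0$, set all arrows except $x_i,\varepsilon,\gamma_i$ to zero. This commutes with $\mathrm d$ on words not involving $t$, and it gives $u\zeta+\mathrm d\theta=0$.

The remaining complex splits according to the cyclic word obtained by substituting $\varepsilon x_i\varepsilon$ for $\gamma_i$. Take the component of
$$w=\varepsilon x_1\varepsilon x_2\varepsilon x_2\varepsilon x_2.$$
Only the constant term of $u$ contributes to it, so $\zeta$ would be a boundary there.

In degree $-1$ this component has a basis $w_1,\dots,w_4$, where $w_j$ has a letter $\gamma$ in place of the $j$-th letter $x$ and its two neighbours. Adjacent positions share an $\varepsilon$, so two letters $\gamma$ can only occupy opposite positions. The boundaries are therefore spanned by $w_1-w_3$ and $w_2-w_4$. But $\zeta=w_1-w_2$ is not in this span, a contradiction. ∎
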